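# Analytic regularity in polytopes and the sharp exponent of *hp* approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove anisotropic weighted analytic regularity for variational systems with piecewise analytic data on straight or curved polytopes of any dimension $d$. The only hypothesis on the operator is that it has closed range and finite-dimensional kernel on the energy space. In three dimensions the result covers all weak solutions of the stationary Navier–Stokes equations and of the heterogeneous Maxwell equations. We deduce that conforming simplicial finite elements with $N$ degrees of freedom approximate these solutions with error $\exp(-bN^{1/(2d-1)})$. We also prove that no choice of convex cells and polynomial degrees improves the exponent $1/(2d-1)$.

## 1. Introduction

### 1.1. Previous results

The program of Babuška and Guo [3, 4, 15] seeks to show that elliptic problems with piecewise analytic data have weighted analytic solutions, and hence that $hp$ finite elements converge like $\exp(-bN^{1/3})$ in two dimensions and $\exp(-bN^{1/5})$ in three. The best results known to me are these.

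* **Polyhedra.** Costabel, Dauge and Nicaise [8] proved the three-dimensional regularity for coercive, linear, homogeneous systems with constant coefficients, plane faces, and Dirichlet or Neumann conditions. Their Section 8 leaves variable coefficients, general boundary conditions, transmission problems, Stokes and Maxwell to further work.
* **Fluids.** Weighted analytic regularity is known in polygons, for Stokes [16] and for Navier–Stokes with small data [17, 19]. See also [21].
* **Maxwell.** Analytic regularity is known in polygons [9] and for analytic boundaries and interfaces [20]. In polyhedra there are anisotropic estimates of finite order [6].
* **Approximation.** Schötzau, Schwab and Wihler [22, 23] proved the rate $\exp(-bN^{1/5})$ on axiparallel hexahedral meshes. For the fractional Laplacian, regularity is known in polyhedra [12] and exponential convergence on the cube [5].
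* **Optimality.** Matching lower bounds are classical in one dimension [11, 14]. I know of none for arbitrary meshes when $d\ge2$.

### 1.2. Setting

Let $d\ge2$, and let $\mathcal K$ be a finite simplicial complex in $\mathbb R^d$ whose maximal simplices have dimension $d$. A *facet* is a $(d-1)$-simplex, and $\Sigma$ is the $(d-2)$-skeleton. Let $\Omega$ be the interior of $|\mathcal K|$, possibly with some closed facets (cracks) removed. We assume that the vertices have $d+1$ colours and that every $d$-simplex carries all colours. One barycentric subdivision achieves this.

Let $x$ be interior to a $d$-simplex $T$ with barycentric coordinates $\lambda_0,\dots,\lambda_d$. Let $r(x)$ be the **second smallest** of the $\lambda_i(x)$, so that $r\asymp\operatorname{dist}(\cdot,\Sigma)$. Put
$$w_i=\max(\lambda_i,r),\qquad D_\delta(x)=\{z\in\mathbb C^d:\ |\lambda_i(z)-\lambda_i(x)|<\delta w_i(x),\ 0\le i\le d\}.$$
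These sets are elongated along the faces in $\Sigma$, and they cross the facets.

**Definition.** A function $U$, analytic inside each $d$-simplex, belongs to $\mathcal A$ if there are $\delta,C,M$ such that its germ at every such $x$ extends holomorphically to $D_\delta(x)$, with
$$U^*_\delta(x):=\sup_{D_\delta(x)}|U|\le C\,r(x)^{-M}.$$
It belongs to $\mathcal A_0$ if one can take $M=0$. It belongs to $\mathcal A_+$ if $U\in\mathcal A$ and $r^{-s}U\in L^2(\Omega)$ for some $s>0$.

Functions analytic near each closed simplex belong to $\mathcal A_0\subset\mathcal A_+$. They may jump across facets.

For each side $\Gamma$ of a boundary facet, fix a subspace $V_\Gamma\subset\mathbb C^n$ spanned by real vectors. For $m\ge0$ set
$$V=\{v\in H^1(\Omega)^n:\ v|_\Gamma\in V_\Gamma\text{ for all }\Gamma\},\qquad X=V\times L^2(\Omega)^m.$$
For $\mathbf u=(u,\pi)\in X$ write $D\mathbf u=(\nabla u,\pi)$ and $J\mathbf u=(\nabla u,\pi,u)$. With bilinear dot products, we consider
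$$\int_\Omega A\,J\mathbf u\cdot J\mathbf v+\int_\Omega g(x,u,\nabla u)\cdot v=\int_\Omega F\cdot J\mathbf v\qquad\text{for all }\mathbf v=(v,q)\in X.\tag{1}$$
Here $A\in\mathcal A_0$ and $F\in\mathcal A_+$. If $d\le3$, the components of $g$ are linear combinations of $u_iu_j$, $u_iu_ju_k$ and $u_i\partial_ju_k$ with coefficients in $\mathcal A_0$. If $d\ge4$, then $g=0$. The first integral defines an operator $\mathcal L:X\to X'$, and we assume:

**(H)** $\mathcal L$ has finite-dimensional kernel and closed range.

### 1.3. New results

**Theorem 1.** *Under (H), every solution $\mathbf u\in X$ of (1) satisfies $J\mathbf u\in\mathcal A_+$.*

The theorem applies in particular to the following problems.

* Second-order systems satisfying Gårding's inequality on $V$. This includes transmission, eigenvalue and semilinear problems.
* The Stokes and, for $d\le3$, Navier–Stokes equations on Lipschitz polytopes, with any combination of no-slip, slip and traction-free faces. Here (H) follows from Korn's inequality and the fact that $\operatorname{div}H^1_0$ consists of all $L^2$ functions of mean zero. No smallness, uniqueness or nondegeneracy of the solution is needed.
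* Curved polytopes $\Psi(\Omega)$, where $\Psi$ is bi-Lipschitz and analytic near each closed simplex. Pulling back by $\Psi$ preserves the form of (1), hypothesis (H), and piecewise analyticity.

**Theorem 2.** *Let $\Omega\subset\mathbb R^3$ be Lipschitz. Let $\varepsilon,\mu\in\mathcal A_0$ be matrix fields with uniformly positive definite Hermitian parts, let $k\in\mathbb C\setminus\{0\}$, and let $j\in\mathcal A_+$. Suppose that $E\in H_0(\operatorname{curl})$ and $H\in H(\operatorname{curl})$ satisfy*
$$\operatorname{curl}E=ik\mu H,\qquad \operatorname{curl}H=-ik\varepsilon E+j.$$
*Then $E,H\in\mathcal A_+$. Moreover, $E=Z+\nabla\varphi+e_0$, where $Z$ and $\varphi$ are in $H^1_0$, the fields $Z,\nabla Z,\varphi,\nabla\varphi$ are in $\mathcal A_+$, and $e_0\in H_0(\operatorname{curl})$ is constant on each simplex.*

This also covers curved polyhedra, by pulling back $E$ and $H$ as 1-forms.

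For globally analytic data, only the true edges and corners matter. Let $r_e$ and $r_c$ be the distances to the edges and corners of a polyhedron. Let $\partial_\parallel$ and $\partial_\perp$ denote derivatives parallel and perpendicular to a nearest edge.

**Corollary 3.** *Let $\Omega\subset\mathbb R^3$ be a Lipschitz polyhedron. Let all coefficients and data be analytic near $\overline\Omega$, with $V_\Gamma$ constant on each face. Let $W=J\mathbf u$ in Theorem 1, or $W=(E,H)$ in Theorem 2. Then for some $s,C>0$ and all $\alpha$,*
$$\big\|r_e^{-s}\,r_c^{\alpha_\parallel}r_e^{|\alpha_\perp|}\,\partial_\parallel^{\alpha_\parallel}\partial_\perp^{\alpha_\perp}W\big\|_{L^2(\Omega)}\le C^{|\alpha|+1}\alpha!.$$
*The factor $r_e^{-s}$ may be replaced by $r_e^\epsilon\omega$, for any $\epsilon>0$ and any product $\omega$ of powers of distances to individual edges and corners such that $\omega W\in L^2$.*

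In particular, $u$ belongs to Guo's class, denoted $\mathsf B_{-1-s}(\Omega)$ in [8].

Section 6 constructs conforming simplicial meshes $\mathcal T_p$ that depend only on $\mathcal K$ and $p$. Let $\mathcal P_p$ denote the possibly discontinuous piecewise polynomials of degree at most $p$ on $\mathcal T_p$. This space has dimension $N\le Cp^{2d-1}$.

**Theorem 4.** *For the solutions in Theorems 1 and 2 there are $C,b>0$ such that each of*
$$\inf_{v\in V\cap\mathcal P_p^n}\|u-v\|_{H^1},\qquad \inf_{q\in\mathcal P_p^m}\|\pi-q\|_{L^2},\qquad \inf_{e\in H_0(\operatorname{curl})\cap\mathcal P_p^3}\|E-e\|_{H(\operatorname{curl})}$$
*is at most $C\exp(-bN^{1/(2d-1)})$.*

These are the usual Lagrange, discontinuous and second-kind Nédélec spaces. For coercive linear problems, Céa's lemma gives the same rate for the Galerkin solutions. For the other problems, Theorem 4 concerns best approximation; discrete stability is not addressed here.

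**Theorem 5.** *Let $\Omega=(-1,1)^d\setminus[0,1)^d$, and let $u\in H^1_0(\Omega)$ solve $-\Delta u=1$. Partition $\Omega$, up to a null set, into finitely many convex cells $K$. Choose any polynomials $P_K$ of degrees at most $p_K$, and put $N=\sum_K\binom{p_K+d}{d}$. Then, with $C$ depending only on $d$,*
$$\Big(\sum_K\|\nabla(u-P_K)\|_{L^2(K)}^2\Big)^{1/2}\ge\exp\big(-CN^{1/(2d-1)}\big).$$

No shape regularity or continuity is assumed. With this count of degrees of freedom, the exponent $1/3$ is therefore optimal on the L-shaped domain, and $1/5$ is optimal on the Fichera corner.

### 1.4. Method

Rescaling the barycentric coordinates defines a group of diffeomorphisms of a simplex that preserves every face. The implicit function theorem in the energy space shows that the solution is analytic along this group. This treats all edges, corners and their interactions at once. The Cauchy–Kovalevskaya theorem then carries the solution across the facets.

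Deriving analyticity from a transformation group is Angenent's "parameter trick" [1]. Holomorphic dependence on domain deformations also underlies shape holomorphy [7]. Mellin analysis is not used.

## 2. Preliminaries

If $x'\in D_\delta(x)\cap T$ and $\delta\le\frac12$, then
$$(1-\delta)w_i(x)\le w_i(x')\le(1+\delta)w_i(x).\tag{2}$$
Indeed, at least $d$ coordinates of $x'$ are at least $(1-\delta)r(x)$, and at least two are at most $(1+\delta)r(x)$. This gives the inequality for $r$, and hence for $w_i$.

A *weight* is a finite product of real powers of distances to nonempty subcomplexes of $\Sigma$. On $T$, the distance to a face $\tau$ of codimension at least two is comparable to $\max_{i\notin\tau}w_i$. So a weight varies by a bounded factor on $D_{1/2}(x)\cap T$, and is bounded by a constant times a power of $r$.

**Lemma 6.** *Let $U\in\mathcal A$, and let $\omega$ be a weight with $\omega U\in L^2$. For every $\epsilon>0$ there is $\delta>0$ with $r^\epsilon\omega U^*_\delta\in L^2$. If $U\in\mathcal A_+$, then $U^*_\delta\in L^2$ and $U^*_\delta\le Cr^{-d/2}$ for some $\delta$.*

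*Proof.* Number the vertices so that $\lambda_0(x)$ is largest. Use the coordinates $\zeta_i=(\lambda_i(z)-\lambda_i(x))/w_i(x)$, $1\le i\le d$. Then
$$\{|\zeta|_\infty<\delta/d\}\subset D_\delta(x)\subset\{|\zeta|_\infty<\delta\}.$$
Thus $U$ is holomorphic and $O(r^{-M})$ on a fixed polydisc $|\zeta|_\infty<\delta_0$. Its Taylor polynomial of degree $k$ has error at most $Cr^{-M}(\delta/\delta_0)^k$ on $|\zeta|_\infty\le\delta\le\delta_0/2$.

For small $\delta$, the real cube $Q(x)=\{0<\zeta_i<\delta\}$ lies in $T$. Expansion in Legendre polynomials bounds any polynomial of degree $k$ on $|\zeta|_\infty\le\delta$ by $C_0^{k+1}$ times its root mean square on $Q(x)$, where $C_0=C_0(d)>1$. Hence
$$U^*_\delta(x)\le CC_0^k\Big(\frac1{|Q(x)|}\int_{Q(x)}|U|^2\Big)^{1/2}+Cr^{-M}(C_0\delta/\delta_0)^k.$$
Take $k=\lceil\epsilon\log(1/r)/\log C_0\rceil$. Given $M'$, a sufficiently small $\delta$ gives
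$$U^*_\delta(x)\le Cr^{-\epsilon}\Big(\frac1{|Q(x)|}\int_{Q(x)}|U|^2\Big)^{1/2}+Cr^{M'}.\tag{3}$$

If $x'\in Q(x)$, then (2) gives $x\in D_{2d\delta}(x')$ and $|Q(x)|\asymp|D_{2d\delta}(x')\cap\mathbb R^d|$. The first claim follows from (3) and Fubini's theorem. For the second, take $\omega\asymp r^{-s}$ and $\epsilon=s$, and use $|Q(x)|\ge cr^d$. ∎

**Reduction to one simplex.** Let $\Psi_k:T\to T_k$ be the colour-preserving affine maps from a fixed simplex onto the $d$-simplices of $\mathcal K$. Replace $\mathbf u$ by the vector $(\mathbf u\circ\Psi_k)_k$.

The boundary conditions, and the matching of traces across interior facets, become conditions
$$v|_{\{\lambda_i=0\}}\in V_i,\qquad 0\le i\le d,$$
for fixed subspaces $V_i$. The form of (1), hypothesis (H) and the classes $\mathcal A,\mathcal A_0,\mathcal A_+$ are preserved. In Sections 3 and 4 we may therefore assume that $\Omega$ is the interior of one simplex $T$.

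## 3. Two consequences of (H)

Let $\mathcal L_0\mathbf w(\mathbf v)=\int A_0D\mathbf w\cdot D\mathbf v$ be the principal part of $\mathcal L$. By Rellich's theorem, $\mathcal L-\mathcal L_0$ is compact. Property (H) is stable under compact perturbations, so it holds for $\mathcal L_0$.

Polynomials are dense in $L^2$. Hence, for any finite-dimensional subspace of $X$, some finite vector of polynomial moments
$$\mathfrak m(\mathbf w)=\Big(\int_T\mathbf w\cdot P_j\Big)_j$$
is injective on that subspace. Applying this to $\ker\mathcal L_0$ gives
$$\|\mathbf w\|_X\le C\big(\|\mathcal L_0\mathbf w\|_{X'}+|\mathfrak m(\mathbf w)|\big).\tag{4}$$

For a real unit vector $\xi$, define a square matrix $S(x,\xi)$ by
$$S(x,\xi)(a,b)=(G\xi,G'),\qquad\text{where }(G,G')=A_0(x)(a\otimes\xi,b).$$

**Lemma 7.** *The matrices $S(x,\xi)$ have uniformly bounded inverses.*

*Proof.* Insert $\mathbf w_k=\eta e^{ik\xi\cdot x}(a/(ik),b)$ in (4), where $\eta\in C_c^\infty(\Omega)$. As $k\to\infty$, the moments tend to zero and $\|\mathbf w_k\|_X\to\|\eta\|_{L^2}|(a,b)|$.

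Write $G=(G\xi)\otimes\xi+G^\perp$, so that $G^\perp\xi=0$. Then
$$\operatorname{div}(\eta e^{ik\xi\cdot x}G^\perp)=e^{ik\xi\cdot x}\operatorname{div}(\eta G^\perp)$$
tends to zero weakly in $L^2$, and hence strongly in $V'$. Therefore
$$\limsup_k\|\mathcal L_0\mathbf w_k\|_{X'}\le\|\eta\,S(\cdot,\xi)(a,b)\|_{L^2}.$$
Now concentrate $\eta$ at $x$. ∎

The next lemma is an estimate of Meyers type.

**Lemma 8.** *Every solution of (1) has $J\mathbf u\in L^q$ for some $q>2$. Consequently $r^{-s}J\mathbf u\in L^2$ for some $s>0$.*

*Proof.* We first write
$$\mathcal L_0\mathbf u(\mathbf v)=\int G\cdot J\mathbf v,\qquad G\in L^{q_0},\quad q_0>2.$$
To see that this is possible, note that $u\in L^{q_0}$ for $q_0$ near 2. The same holds for $F$, since $|F|^{2+\epsilon}\le Cr^{-M\epsilon}|F|^2$. The remaining terms have the form $\int f\cdot v$, with $f\in L^2$, or with $f\in L^{3/2}$ and $d\le3$. They are continuous on $W^{1,q_0'}$ for $q_0$ near 2, and so have the required representation.

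Fix $x_0\in T$ and $0<\rho\le\operatorname{diam}T$. Put
$$B_k=T\cap B(x_0,k\rho),\qquad \langle f\rangle_a=\Big(\rho^{-d}\int_{B_3}|f|^a\Big)^{1/a},\qquad \vartheta=\frac{2d}{d+1}.$$
The conjugate exponent $\vartheta'$ is also the Sobolev exponent of $\vartheta$.

For $v\in V$, let $\bar v$ be its mean on $B_3$. Let $c(v)$ be the orthogonal projection of $\bar v$ onto the intersection of those $V_i$ whose facets meet $B_2$. Each such facet has area at least $c\rho^{d-1}$ in $B_3$. The trace and Poincaré inequalities give $\operatorname{dist}(\bar v,V_i)\le C\rho\langle\nabla v\rangle_\vartheta$.

In finite dimensions, the distance to an intersection of fixed subspaces is at most a constant times the sum of the distances to them. The Sobolev–Poincaré inequality therefore yields
$$\langle v-c(v)\rangle_{\vartheta'}\le C\rho\langle\nabla v\rangle_\vartheta.\tag{5}$$

Take a cutoff $\eta$ that equals 1 on $B_1$, is supported in $B(x_0,2\rho)$, and has $|\nabla\eta|\le C/\rho$. Put $\mathbf v^\sharp=(\eta(v-c(v)),\eta q)$. Then $\mathbf v^\sharp\in X$ and $\|\mathbf v^\sharp\|_X\le C\|\mathbf v\|_X$. By the product rule,
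$$\mathcal L_0\mathbf u^\sharp(\mathbf v)=\mathcal L_0\mathbf u(\mathbf v^\sharp)+\int A_0\big((u-c(u))\otimes\nabla\eta,0\big)\cdot D\mathbf v-\int A_0D\mathbf u\cdot\big((v-c(v))\otimes\nabla\eta,0\big).$$
By (5) and Hölder's inequality, the right side is at most $C\rho^{d/2}(\langle G\rangle_2+\langle D\mathbf u\rangle_\vartheta)\|\mathbf v\|_X$ in modulus. Also $|\mathfrak m(\mathbf u^\sharp)|\le C\rho^d\langle D\mathbf u\rangle_\vartheta$. So (4) gives
$$\rho^{-d/2}\|D\mathbf u\|_{L^2(B_1)}\le C\langle D\mathbf u\rangle_\vartheta+C\langle G\rangle_2.$$

Extend $D\mathbf u$ and $G$ by zero. We then have a reverse Hölder inequality on all small balls in $\mathbb R^d$, with $\vartheta<2<q_0$. Gehring's lemma in the form of Giaquinta and Modica [13, Ch. V] gives $D\mathbf u\in L^q$ for some $q>2$. The last claim follows from Hölder's inequality, since $r^{-1}\in L^1$. ∎

## 4. Proof of Theorem 1

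By Lemma 8, it remains to prove that $J\mathbf u\in\mathcal A$.

### Step 1. Analyticity along a group

For $t\in\mathbb R^{d+1}$ define $\Phi_t:T\to T$ by
$$\lambda_i(\Phi_tx)=\frac{e^{t_i}\lambda_i(x)}{\sum_je^{t_j}\lambda_j(x)}.$$
These maps form a group of diffeomorphisms of the closed simplex, and they preserve each face. So $\mathbf w\mapsto\mathbf w\circ\Phi_t$ is a strongly continuous group on $X$.

**Proposition 9.** *The map $t\mapsto\mathbf u\circ\Phi_t$ extends holomorphically, with values in $X$, to a neighbourhood of $0$ in $\mathbb C^{d+1}$.*

*Proof.* For $\mathbf w=(w,\chi)$ put $J_t\mathbf w=(\nabla w\,(D\Phi_t)^{-1},\chi,w)$. Define $\mathcal F(t,\mathbf w)\in X'$ by
$$\mathcal F(t,\mathbf w)\mathbf v=\int_T\Big[\big((A\circ\Phi_t)J_t\mathbf w-F\circ\Phi_t\big)\cdot J_t\mathbf v+g\big(\Phi_t,w,\nabla w(D\Phi_t)^{-1}\big)\cdot v\Big]\det D\Phi_t.$$
Testing (1) with $\mathbf v\circ\Phi_{-t}$ and changing variables gives $\mathcal F(t,\mathbf u\circ\Phi_t)=0$ for real $t$.

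For small complex $t$ we have $|\lambda_i(\Phi_tx)-\lambda_i(x)|\le C|t|\lambda_i(x)$, so $\Phi_tx\in D_\delta(x)$. By Cauchy's estimates, $A\circ\Phi_t$ and the transformed coefficients of $g$ are holomorphic in $t$ with values in $L^\infty$. By Lemma 6, $F\circ\Phi_t$ is holomorphic with values in $L^2$. For $d\le3$, each monomial in $g$ is a continuous polynomial map from $H^1$ to $L^{3/2}$, and $L^{3/2}$ maps compactly into $V'$.

Hence $\mathcal F$ is holomorphic near $(0,\mathbf u)$, and $\mathcal L_1=\partial_{\mathbf w}\mathcal F(0,\mathbf u)$ is a compact perturbation of $\mathcal L$.

Choose polynomial moments $\mathfrak m$ that are injective on $\ker\mathcal L_1$. Then $(\mathcal L_1,\mathfrak m)$ is an injective operator with closed range between Hilbert spaces, so it has a bounded left inverse $\mathcal R$. The key observation is that
$$a(t):=\mathfrak m(\mathbf u\circ\Phi_t)=\Big(\int_T\mathbf u\cdot(P_j\circ\Phi_{-t})\det D\Phi_{-t}\Big)_j$$
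extends holomorphically near $t=0$, whatever the regularity of $\mathbf u$.

The map
$$\mathcal G(t,\mathbf w)=\mathcal R\big(\mathcal F(t,\mathbf w),\ \mathfrak m(\mathbf w)-a(t)\big)$$
is thus holomorphic, with $\mathcal G(0,\mathbf u)=0$ and $\partial_{\mathbf w}\mathcal G(0,\mathbf u)=I$. By the implicit function theorem, its zeros near $(0,\mathbf u)$ form the graph of a holomorphic map. By strong continuity, this graph contains $(t,\mathbf u\circ\Phi_t)$ for small real $t$. ∎

### Step 2. Pointwise bounds

Choose any numbering of the vertices, and use the coordinates $y_i=\lambda_i/\lambda_0$, $1\le i\le d$. For $t_0=0$, the group acts by $y_i\mapsto e^{t_i}y_i$.

Let $W=J\mathbf u$. Then $W\circ\Phi_t=J_t(\mathbf u\circ\Phi_t)$ is holomorphic with values in $L^2$. Differentiating at $t=0$ gives
$$\|(y\partial_y)^\alpha W\|_{L^2((0,4)^d)}\le C^{|\alpha|+1}\alpha!.$$
For $d\le3$, the same bound holds for $u$ in $L^6$.

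Apply Sobolev's embedding on unit cubes in the variables $\log y_i$, and sum the Taylor series. We obtain $\delta_1>0$ such that, for every $y\in(0,1]^d$, the function $W$ is holomorphic on $\{|z_i-y_i|<\delta_1y_i\}$. On this polydisc,
$$|W|\le C(y_1\cdots y_d)^{-1/2},\qquad\text{and}\qquad |u|\le C(y_1\cdots y_d)^{-1/6}\ \text{ if }d\le3.\tag{6}$$

### Step 3. Crossing a facet

Given $x$, number the vertices so that $1\ge y_1\ge\dots\ge y_d>0$. Put $h_i=y_i$ for $i<d$, and $h_d=h=y_{d-1}\asymp r(x)$.

Since $\lambda_0(x)\ge1/(d+1)$, the sets $D_\delta(x)$ and the polydiscs $\{|z_i-y_i|<\delta h_i\}$ contain one another after multiplying $\delta$ by constants. We must therefore enlarge the last radius in Step 2 from a multiple of $y_d$ to a multiple of $h$.

Write (1) in the coordinates $y$, and from now on let $W=(\nabla_yu,\pi,u)$. Lemma 7 and (6) remain valid.

The strong form of (1) has $n$ equations coming from $v$ and $m$ equations coming from $q$. Differentiate the latter with respect to $y_d$. Up to the signs of rows, the matrix multiplying $(\partial_d^2u,\partial_d\pi)$ is then $S(\cdot,e_d)$. By Lemma 7 and the Schwarz lemma, it has a bounded holomorphic inverse on $\{|z_i-y_i|<\delta_2h_i\}$, for some fixed $\delta_2$.

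Solve for these derivatives, and add the identities $\partial_du=(\nabla u)_d$ and $\partial_d(\nabla u)_j=\partial_j(\nabla u)_d$ for $j<d$. This gives
$$\partial_dW=\sum_{j<d}B_j\partial_jW+B_0W+B'g(z,u,\nabla u)+f.\tag{7}$$
The matrices $B_j$, $1\le j<d$, involve only the components $(\nabla u,\pi)$. After decreasing $\delta_2$, Cauchy's estimates and Lemma 6 show that on the polydisc
$$B_j,\ B'=O(1),\qquad B_0=O(h^{-1}),\qquad f=O(h^{-1-d/2}).$$

We use the uniform Cauchy–Kovalevskaya theorem given by the method of majorants. Consider a system
$$\partial_d\widehat W=\sum_{j<d}\widehat B_j(\zeta)\partial_j\widehat W+\widehat G(\zeta,\widehat W).$$
Suppose that $\widehat B_j$ and $\widehat G$ are holomorphic and bounded by $K$ for $|\zeta|_\infty<\rho$ and $|\widehat W|<2$. Suppose that the data on $\{\zeta_d=0,\ |\zeta|_\infty<\rho\}$ are holomorphic and bounded by 1. Then the unique holomorphic solution germ extends to $|\zeta|_\infty<\rho_0$ with $|\widehat W|<2$. The radius $\rho_0\le\rho$ depends only on $K$, $\rho$ and the dimensions.

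Put $\rho=\min(\delta_1,\delta_2/2,1)$. Let $\sigma\le\rho$ and $\kappa\le1$ be constants to be chosen, and put $\ell=\kappa h$. If $y_d\ge\sigma\ell$, Step 2 already gives the required extension. Otherwise substitute
$$z_j=y_j+h_j\zeta_j\quad(j<d),\qquad z_d=\ell(\sigma+\zeta_d),$$
and set
$$\widehat W=(\ell^2\nabla u,\ \ell^2\pi,\ \ell u)\quad\text{if }d\le3,\qquad \widehat W=\ell^dW\quad\text{if }d\ge4.$$

Then (7) takes the form above, with $K$ independent of $x$, $\sigma$ and $\kappa$. Indeed:

* the ratios $\ell/h_j$ and $\ell/h$ are at most 1;
* the source becomes $O(\ell^{1/2})$;
* the term $\ell^3g$ is a polynomial in $\widehat W$ with bounded coefficients.

Apply (6) at the point $(y_1,\dots,y_{d-1},\sigma\ell)$, whose coordinates have product at least $\sigma\ell^d$. The Cauchy data are bounded by $C\sigma^{-1/2}\ell^{1/2}$.

Now choose $\sigma=\rho_0/2$, and then choose $\kappa$ so that $C\sigma^{-1/2}\kappa^{1/2}\le1$. The function $W$ extends to $|\zeta|_\infty<\rho_0$, with $|W|\le Ch^{-d}$. The point $y$ corresponds to $\zeta_j=0$ for $j<d$ and $|\zeta_d|<\rho_0/2$. So the extension covers a polydisc about $y$ with radii $ch_i$. Hence $J\mathbf u\in\mathcal A$. ∎

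## 5. Maxwell's equations and the classical weights

### Proof of Theorem 2

We embed Maxwell's equations in a system of the form (1). We use the following facts about bounded Lipschitz domains [10].

* $\operatorname{curl}(H^1_0)^3=\operatorname{curl}H_0(\operatorname{curl})$. This space is closed and has finite codimension among the divergence-free $L^2$ fields with zero normal trace.
* $\operatorname{curl}(H^1)^3=\operatorname{curl}H(\operatorname{curl})$. This space is closed and has finite codimension among all divergence-free $L^2$ fields.

Let $X_1=(H_0^1)^3\times H^1$ and $X_2=(H^1)^3\times H^1_0$. Define $B_\nu:X_\nu\to(L^2)^3$ by $B_\nu(Z,a)=\operatorname{curl}Z+\nabla a$. The two summands are orthogonal. By the Helmholtz decompositions, each $B_\nu$ has closed range of finite codimension.

Let $z_1=(Z,a_1)$ and $z_2=(Y,a_2)$ be the solutions of least $H^1$ norm of
$$B_1z_1=\operatorname{curl}E,\qquad B_2z_2=\operatorname{curl}H.$$
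Orthogonality gives $\nabla a_\nu=0$. Since the ranges are closed, there are multipliers $\Lambda_\nu\in(L^2)^3$ with
$$\int(\nabla z_\nu\cdot\nabla z'+z_\nu\cdot z')+\int\Lambda_\nu\cdot B_\nu z'=0\qquad(z'\in X_\nu).\tag{8}$$

The extension of $E-Z$ by zero is curl-free. It is therefore the gradient of a function that is locally constant outside $\overline\Omega$. Subtracting a piecewise linear function with the same boundary values gives
$$E=Z+\nabla\varphi+e_0,\qquad\varphi\in H^1_0,$$
with $e_0\in H_0(\operatorname{curl})$ piecewise constant.

The field $H-Y$ is also curl-free. Its de Rham class is represented by a closed Whitney form $h_0$ [2], which is piecewise constant. Thus
$$H=Y+\nabla\psi+h_0,\qquad\psi\in H^1.$$

Maxwell's equations now imply, for all $\varphi'\in H^1_0$ and $\psi'\in H^1$,
$$\int\varepsilon(\nabla\varphi+Z+e_0)\cdot\nabla\varphi'=\frac1{ik}\int j\cdot\nabla\varphi',\qquad \int\mu(\nabla\psi+Y+h_0)\cdot\nabla\psi'=0,\tag{9}$$
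and, in $L^2$,
$$B_1z_1=ik\mu(Y+\nabla\psi+h_0),\qquad B_2z_2=-ik\varepsilon(Z+\nabla\varphi+e_0)+j.\tag{10}$$

Equations (8)–(10) form a system (1), with $u=(\varphi,\psi,z_1,z_2)$, $\pi=(\Lambda_1,\Lambda_2)$ and data in $\mathcal A_+$.

The terms in (9) that contain $Z$ and $Y$ are compact. Without them, the operator is block triangular. Its diagonal blocks are two scalar operators satisfying Gårding's inequality, and the two operators
$$\begin{pmatrix}I&B_\nu^{*}\\ B_\nu&0\end{pmatrix}.$$
The latter are Fredholm, because $B_\nu$ has closed range of finite codimension. So (H) holds, and Theorem 1 gives all the claims. ∎

### Proof of Corollary 3

The conclusion $W\in\mathcal A_+$ holds for every coloured triangulation compatible with the faces, edges and corners of $\Omega$. We combine finitely many of them.

Let $\tau$ be the direction of an edge nearest to $x$. Call a triangulation *good* on a set if, at almost every point $x$ of that set and with uniform constants, $r\asymp r_e$ and
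$$x+\{a\tau+z:\ |a|<c\delta r_c,\ |z|<c\delta r_e\}\subset D_\delta(x).$$
The definition of $w_i$ shows that a triangulation is good in each of the following places.

1. Near a point of $\overline\Omega\setminus\Sigma$. There all $w_i\asymp1$.
2. Near a point of an open edge of $\Omega$ that is not a vertex of $\mathcal K$. There $w_0\asymp w_1\asymp1$ and $w_2=w_3\asymp r_e$, where the vertices $0$ and $1$ lie on that edge.
3. In a small truncated cone at a corner, around the direction of an edge of $\Omega$. There $w_0\asymp1$, $w_1\asymp r_c$ and $w_2=w_3\asymp r_e$.
4. In a small truncated cone at a corner, around a direction that is not that of an edge of $\mathcal K$. There $r\asymp r_e\asymp r_c$.

Start with a barycentric subdivision. Move its vertices slightly within the open edges, open faces or interior of $\Omega$ that contain them, keeping the corners fixed. The result is again a coloured triangulation.

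Every edge of $\mathcal K$ that is not contained in an edge of $\Omega$ has an endpoint that can move in at least two dimensions. Given a point that is not a corner, or a direction at a corner, a generic perturbation therefore puts it in one of the cases 1–4.

The set $\overline\Omega$, with each corner replaced by its set of directions, is compact. So the good sets of finitely many triangulations cover $\Omega$. On each of them, apply Lemma 6 and Cauchy's estimates. ∎

## 6. Proof of Theorem 4

### The mesh

Split each $d$-simplex into the $(d+1)!$ chambers on which the order of the barycentric coordinates is fixed. Write $\lambda_{(0)}\ge\dots\ge\lambda_{(d)}$ for the ordered coordinates. The continuous map $y_i=\lambda_{(i)}/\lambda_{(0)}$ sends each chamber projectively onto
$$\Delta=\{1\ge y_1\ge\dots\ge y_d\ge0\}.$$

Cut $\Delta$ by the hyperplanes $y_i=2^{-j}$, for $1\le i\le d-1$ and $1\le j\le p$. No cut is made in $y_d$. Subdivide the resulting complex barycentrically, and pull it back to all the chambers. Projective maps preserve simplices, so this gives a conforming simplicial mesh $\mathcal T_p$.

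For a cell of the cut $\Delta$ and $i<d$, let $h_i$ be the upper endpoint of its dyadic $y_i$-interval. Put $h_d=h_{d-1}$. The inequality $y_i\ge y_{i+1}$ is redundant on the cell unless $h_i=h_{i+1}$. So in the variables $y_i/h_i$, the cell belongs to a finite list of polytopes. This has three consequences.

* The mesh has $O(p^{d-1})$ simplices, so $N\le Cp^{2d-1}$.
* Each $K\in\mathcal T_p$ contains a ball of radius $ch_d$ and has volume at most $Ch_d^2$. If $\hat v$ is the affine pull-back of $v$ to a reference simplex $\widehat K$, then
$$\|v\|_{H^1(K)}\le C\|\hat v\|_{W^{1,\infty}(\widehat K)}.\tag{11}$$
* For $x,x'\in K$,
$$|\lambda_i(x')-\lambda_i(x)|\le C\max(w_i(x),2^{-p}).\tag{12}$$

We prove that any $u\in V$ with $u,\nabla u\in\mathcal A_+$ can be approximated in $H^1$ from $V\cap\mathcal P_p^n$ with error $Ce^{-bp}$. The mesh is the same on every simplex of $\mathcal K$. So the reduction of Section 2 lets us work on one simplex $T$, with vertices $a_0,\dots,a_d$. We may assume that $p$ is large.

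### Step 1. Modification near $\Sigma$

Let $\rho=2^{-l}\le1/(8d)$, with $l\le p$. For a set $\tau$ of indices with $1\le|\tau|\le d-1$, identified with a face of $T$, define
$$\theta_\tau(x)=\rho^{-1}\big|\{a\in(\rho,2\rho):\ \{i:\lambda_i(x)>a\lambda_{(0)}(x)\}=\tau\}\big|,\qquad \theta=1-\sum_\tau\theta_\tau.$$
These functions are nonnegative and have Lipschitz constants $O(1/\rho)$. On each mesh simplex $K$ they are affine in $y$. Moreover:

* if $\theta\not\equiv0$ on $K$, then $r\ge\rho/(d+1)$ on $K$;
* if $\theta_\tau\not\equiv0$ on $K$, then on $K$ we have $\lambda_i\ge\rho/(d+1)$ for $i\in\tau$, and $\lambda_i\le2\rho$ for $i\notin\tau$.

The tube $T_\tau=\{x\in T:\lambda_i\le2\rho\text{ for }i\notin\tau\}$ lies in $\{r\le2\rho\}$. It has the uniformly bi-Lipschitz parametrization
$$x(\xi,\sigma)=\Big(1-\sum_{i\notin\tau}\sigma_i\Big)\xi+\sum_{i\notin\tau}\sigma_ia_i,\qquad \xi\in\tau,\quad 0\le\sigma_i\le2\rho.$$

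Define $u_\tau(x(\xi,\sigma))$ as follows: take the mean of $u(x(\xi,\sigma'))$ over $\rho<\sigma'_i<2\rho$, and project it orthogonally onto $\bigcap_{i\notin\tau}V_i$.

Apply the Poincaré and trace inequalities on each cube of $\sigma$ variables, as in the proof of (5). Together with differentiation under the mean, they give
$$\rho^{-1}\|u-u_\tau\|_{L^2(T_\tau)}+\|\nabla u_\tau\|_{L^2(T_\tau)}\le C\|\nabla u\|_{L^2(T_\tau)}\le C\rho^s.$$
Therefore $\tilde u=\theta u+\sum_\tau\theta_\tau u_\tau$ satisfies
$$\|u-\tilde u\|_{H^1}\le C\rho^s.\tag{13}$$
The function $\tilde u$ is continuous on the closed simplex. It takes values in $V_i$ on $\{\lambda_i=0\}$, because $\theta_\tau$ vanishes there when $i\in\tau$.

### Step 2. Approximation on each element

We claim that the pull-back of $\tilde u|_K$ is holomorphic on a fixed complex neighbourhood of $\widehat K$, and is bounded there by $C\rho^{-M}$ for some $M$.

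By (12), a small complex ball about an interior point of $\widehat K$ is mapped into
$$\{z:\ |\lambda_i(z)-\lambda_i(x)|<\delta'\max(w_i(x),\rho)\},$$
where $\delta'$ can be made as small as we wish. The cutoffs extend to this set, with bound $C/\rho$.

If $\theta\not\equiv0$ on $K$, the set lies in $D_{C\delta'}(x)$, so $u$ extends to it.

If $\theta_\tau\not\equiv0$ on $K$, each $\lambda_i$ with $i\in\tau$ changes on this set by a relative amount $O(\delta')$. So do the barycentric coordinates $\lambda_i/\sum_{j\in\tau}\lambda_j$ of $\xi$. Hence
$$x(\xi(z),\sigma')\in D_{C\delta'}\big(x(\xi(x),\sigma')\big),$$
and $r\ge c\rho$ at the centre. Thus $u_\tau$ extends as well. The extensions on these balls agree on overlaps, since $\widehat K$ is convex. This proves the claim.

By the Bernstein–Walsh–Siciak theorem [24], functions holomorphic and bounded by 1 on a fixed neighbourhood of $\widehat K$ can be approximated uniformly by polynomials of degree $p$ with error $Ce^{-bp}$. By Markov's inequality, the same holds in $W^{1,\infty}$. So there are polynomials $P_K$ whose pull-backs differ from that of $\tilde u$ by at most
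$$\eta:=C\rho^{-M}e^{-bp}$$
in $W^{1,\infty}(\widehat K)$.

### Step 3. Continuity and boundary conditions

For a mesh simplex $f$ of any dimension, let $b_f$ be the product of the hat functions of its vertices. A polynomial of degree at most $p$ on $f$ that vanishes on $\partial f$ has the form $b_fq$, and
$$\|q\|_{L^\infty(f)}\le Cp^C\|b_fq\|_{L^\infty(f)}.$$
Indeed, by Markov's inequality, $|q|$ attains half its maximum on the copy of $f$ shrunk about its barycentre by the factor $1-cp^{-2}$.

Let $R_f$ be the simplicial map that fixes $f$ and sends all other vertices to one fixed vertex of $f$. Extend $b_fq$ as $b_f\,(q\circ R_f)$. This extension is continuous, has degree at most $p$, and vanishes on every mesh simplex that does not contain $f$.

Subtract these extensions in order of increasing dimension. Every polynomial $P$ of degree at most $p$ on $K$ is then written as
$$P=\sum_{f\subset K}\mathcal E_f(P).$$
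Each $\mathcal E_f$ is linear, depends only on $P|_f$, and satisfies $\|\mathcal E_fP\|_\infty\le Cp^C\|P\|_{L^\infty(f)}$.

For each $f$ choose an element $K(f)\supset f$. Let $\Pi_f$ be the orthogonal projection onto the intersection of those $V_i$ whose facets contain $f$. Then
$$u_p=\sum_f\mathcal E_f(\Pi_fP_{K(f)})\in V\cap\mathcal P_p^n.$$
On $f\subset K$ we have $\Pi_f\tilde u=\tilde u$, and hence $|\Pi_fP_{K(f)}-P_K|\le2\eta$. Therefore $\|u_p-P_K\|_{L^\infty(K)}\le Cp^C\eta$.

Markov's inequality, (11) and (13) now give
$$\|u-u_p\|_{H^1}\le C\rho^s+Cp^C\rho^{-M}e^{-bp}.$$
Take $l=\lfloor\epsilon p\rfloor$ with $\epsilon$ small. Both terms then decay exponentially in $p$, and $p\ge cN^{1/(2d-1)}$.

For $\pi$, we have $\|\pi-\theta\pi\|_{L^2}\le C\rho^s$, and Step 2 applies to $\theta\pi$.

For $E$, apply the $H^1$ result to $Z$ and $\varphi$ from Theorem 2, and use the field $Z_p+\nabla\varphi_p+e_0\in H_0(\operatorname{curl})\cap\mathcal P_p^3$. ∎

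## 7. Proof of Theorem 5

We find a region of volume about $n^{d-1}$ in logarithmic coordinates on which a derivative of $u$ is almost a monomial with negative exponents. A polynomial of degree $p$ can match that monomial to exponential accuracy in $n$ only on convex sets of logarithmic diameter $O((p+1)/n)$. Comparing volumes gives $N\ge cn^{2d-1}$.

**Lemma 10.** *Fix $\gamma_1,\dots,\gamma_k\in(-1,0)$. There is $\epsilon>0$ such that the following holds for all large $m$. Let $z_1,\dots,z_k$ be complex affine functions with positive real part on $[-1,1]$, and let $f=\prod_j z_j^{\gamma_j}$. Suppose that a polynomial $Q$ of degree at most $p$, with $p+1\le\epsilon^2m^2$, satisfies $|Q/f-1|\le e^{-m}$ on $[-1,1]$. Then*
$$\max_j|\log z_j(1)-\log z_j(-1)|<D:=\frac{p+1}{\epsilon m}.$$

*Proof.* Suppose not. Pass to an initial subinterval, reparametrize it as $[-1,1]$, and normalize so that $z_j(-1)=1$. We may then assume that $|\log z_j|\le D\le\epsilon m$ on $[-1,1]$ for all $j$, and that $|\log z_i(1)|=D$ for some $i$. The constants in $O(\cdot)$ below do not depend on $\epsilon$.

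Let $t_0$ be the zero of $z_i$. Then
$$D=\Big|\int_{-1}^1\frac{dt}{t-t_0}\Big|,$$
so $|t_0|\le1+2/D$. If $D>10$, then $t_0$ is within $Ce^{-D}$ of $1$ or $-1$, because the integral has imaginary part at most $\pi$ in modulus.

For every $D$ it follows that the Green function $\log|t+\sqrt{t^2-1}|$ of the interval is at most $C/D$ at $t_0$. Its sublevel sets are convex, so the same bound holds on the segment $I=[-1,t_0]$. By Bernstein's lemma, every polynomial $P$ of degree at most $p+k$ satisfies
$$\sup_I|P|\le e^{C(p+k)/D}\sup_{[-1,1]}|P|\le e^{O(\epsilon m)}\sup_{[-1,1]}|P|.\tag{14}$$
The length of $I$ is at most $Cm$.

By Markov's inequality, $|(Q/f)''|\le e^{O(\epsilon m)}$ on $[-1,1]$. Interpolating with $|Q/f-1|\le e^{-m}$ gives $|(Q/f)'|\le e^{-m/2+O(\epsilon m)}$ there. Now
$$R=\Big(\prod_jz_j\Big)f\,(Q/f)'=\Big(\prod_jz_j\Big)\Big(Q'-Q\sum_j\gamma_j\frac{z_j'}{z_j}\Big)$$
is a polynomial of degree at most $p+k$. So (14) gives, on $I$,
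$$|R|\le e^{-m/2+O(\epsilon m)},\qquad |Q|,\ |z_j|\le e^{O(\epsilon m)}.$$

Continue $f$ along $I$ from $-1$ to the first point $t_*$ at which $\min_j|z_j|=e^{-m/(4k)}$. Along this path, $\prod_j|z_j|^{1+\gamma_j}\ge e^{-m/4}$. Hence $|(Q/f)'|\le e^{-m/4+O(\epsilon m)}$.

For small $\epsilon$ and large $m$, integration gives $|Q(t_*)|\ge\frac12|f(t_*)|$. On the other hand, with $\gamma_*=\min_j|\gamma_j|$,
$$|f(t_*)|\ge e^{\gamma_*m/(4k)-O(\epsilon m)},\qquad |Q(t_*)|\le e^{O(\epsilon m)}.$$
This is a contradiction for small $\epsilon$. ∎

### Step 1. The monomial asymptotics

For $2\le k\le d$, consider the Lipschitz cone $C_k=\mathbb R^k\setminus[0,\infty)^k$. The first Dirichlet eigenfunction of its spherical cross-section gives a positive harmonic function $\psi_k$ that vanishes on $\partial C_k$ and is homogeneous of some degree $\nu_k>0$.

The cone $C_k$ contains $\mathbb R\times C_{k-1}$, and the difference has nonempty interior. Strict monotonicity of the first eigenvalue gives
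$$0<\nu_d<\dots<\nu_2=\tfrac23.$$
Choose a complex coordinate $\zeta$ in the $(x_{d-1},x_d)$-plane such that $C_2=\{|\arg\zeta|<3\pi/4\}$. We can take $\psi_2=\operatorname{Re}\zeta^{2/3}$.

We use the boundary Harnack principle [18]: the quotient of two positive harmonic functions that vanish on a Lipschitz boundary portion is positive and Hölder continuous up to that portion, with scale-invariant bounds.

Near $(1,0,\dots,0)$, the cone $C_k$ coincides with $\mathbb R\times C_{k-1}$. By homogeneity, there are $c_k>0$ and $\eta\in(0,1]$ such that
$$\psi_k(s,x')=c_k\,s^{\nu_k-\nu_{k-1}}\psi_{k-1}(x')\big(1+O((|x'|/s)^\eta)\big),\qquad x'\in C_{k-1},\ |x'|\le s/4.\tag{15}$$

For $i\le d-2$, put $z_i=x_i$ and $\gamma_i=\nu_{d-i+1}-\nu_{d-i}$. Put $z_{d-1}=\zeta$ and $\gamma_{d-1}=-\frac13$. All the $\gamma_i$ lie in $(-1,0)$. For a constant $a$ and large $n$, define the convex set
$$G=\big\{x:\ e^{-(a+2i)n}<\operatorname{Re}z_i<e^{-(a+2i-1)n}\ \ (1\le i\le d-1),\quad |\operatorname{Im}\zeta|<\operatorname{Re}\zeta\big\}.$$
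We claim that, if $a=a(d)$ is large enough, then on $G$
$$\partial_\zeta u=c^*f\,\big(1+O(e^{-\eta n})\big),\qquad f=\prod_{i=1}^{d-1}z_i^{\gamma_i},\tag{16}$$
where $c^*=c^*(n)$ is bounded below by a positive constant.

Put $\varrho=e^{-an}$, and split $u=u_1+u_2$ in $H^1_0$, with $-\Delta u_2=\mathbf 1_{|x|<\varrho}$. Comparison with the fundamental solution gives $0\le u_2\le C\varrho^{3/2}$. The boundary Harnack principle gives
$$u_1=c_\varrho\psi_d\,\big(1+O((|x|/\varrho)^\eta)\big)\qquad(|x|<\varrho/2).$$
Since $u_1$ increases as $\varrho$ decreases, $c_\varrho\ge c_{1/2}>0$.

Consider the ball of radius $|\zeta|/10$ about a point of $G$. There (15) gives $\psi_d\ge c\varrho^{2/3}e^{-Cn}$, with $C$ independent of $a$. So $u_2/u_1=O(e^{-n})$ once $a$ is large.

On this ball each $x_i$, $i\le d-2$, varies by a relative amount $O(e^{-n})$. Iterating (15), we find that $u$ agrees, up to a relative error $O(e^{-\eta n})$, with the harmonic function
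$$3c^*\prod_{i\le d-2}x_i^{\gamma_i}\operatorname{Re}\zeta^{2/3},$$
where the $x_i$ are frozen at the centre. The difference has Laplacian $-1$, and $|\zeta|^2=O(e^{-n}u)$. The interior gradient estimate gives (16).

### Step 2. Counting

Let $n$ be large. Suppose that $N\le n^{2d-1}$ and that the error in Theorem 5 is at most $e^{-Bn}$, where $B=B(d)$ is fixed below. There are at most $N$ cells, and $p_K\le Cn^2$.

The map
$$\Lambda=(\log z_1,\dots,\log z_{d-1}):G\to\mathbb R^{d-2}\times\mathbb C$$
has Jacobian at most $e^{C_1n}$. Its image has volume $\frac\pi2n^{d-1}$ and diameter $O(n)$. The sets $K'=K\cap G$ of volume less than $e^{-(C_1+1)n}$ have images of total volume at most $Ne^{-n}\le1$.

Consider any other $K'$. It is convex, of bounded diameter, and has volume at least $e^{-Cn}$. So it contains a ball of radius $e^{-Cn}$.

The polynomial $Q=\partial_\zeta P_K/c^*$ is bounded in $L^2(K')$. Markov's inequality on convex bodies [25], and the Nikolskii inequality that follows from it, give
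$$\|\nabla Q\|_\infty\le\frac{Cp_K^2}{\operatorname{width}K'}\|Q\|_\infty,\qquad \|Q\|_\infty\le C(p_K+1)^d|K'|^{-1/2}\|Q\|_{L^2(K')}.$$
Together with interior estimates for $u$, these show that $Q-\partial_\zeta u/c^*$ has Lipschitz constant at most $e^{Cn}$ on $K'$.

If its modulus exceeded $e^{-n}$ at some point, it would exceed $e^{-n}/2$ on a homothetic copy of $K'$, contained in $K'$, of volume at least $e^{-C'n}$. For $B$ large this contradicts the assumed error bound. Since $|f|\ge1$, (16) now gives
$$|Q/f-1|\le e^{-\eta n/2}\qquad\text{on }K'.$$

Apply Lemma 10, with $m=\eta n/2$, to every segment in $K'$. We obtain
$$\operatorname{diam}\Lambda(K')\le C\,\frac{p_K+1}{n}.$$
If $p_K+1>\epsilon^2m^2$, the lemma does not apply, but the same bound follows from $\operatorname{diam}\Lambda(G)=O(n)$. Summing volumes,
$$\frac\pi2n^{d-1}\le1+C\sum_K\Big(\frac{p_K+1}{n}\Big)^d\le1+\frac{C'N}{n^d}.$$

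Thus, for all large $n$, an error of at most $e^{-Bn}$ forces $N\ge cn^{2d-1}$. Given $N$, choose $n=\lceil C''N^{1/(2d-1)}\rceil$ with $C''$ large enough that this inequality fails. The error then exceeds $e^{-Bn}$, which proves Theorem 5. ∎

## References

1. S. Angenent, Nonlinear analytic semiflows, *Proc. Roy. Soc. Edinburgh A* 115 (1990).
2. D. Arnold, R. Falk, R. Winther, Finite element exterior calculus, homological techniques, and applications, *Acta Numer.* 15 (2006).
3. I. Babuška, B. Guo, Regularity of the solution of elliptic problems with piecewise analytic data I, *SIAM J. Math. Anal.* 19 (1988).
4. I. Babuška, B. Guo, Approximation properties of the h-p version of the finite element method, *Comput. Methods Appl. Mech. Engrg.* 133 (1996).
5. B. Bahr, M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, Exponential convergence of hp-FEM for the integral fractional Laplacian on cuboids, arXiv:2603.09449.
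6. A. Buffa, M. Costabel, M. Dauge, Anisotropic regularity results for Laplace and Maxwell operators in a polyhedron, *C. R. Math.* 336 (2003).
7. A. Cohen, C. Schwab, J. Zech, Shape holomorphy of the stationary Navier–Stokes equations, *SIAM J. Math. Anal.* 50 (2018).
8. M. Costabel, M. Dauge, S. Nicaise, Analytic regularity for linear elliptic systems in polygons and polyhedra, *Math. Models Methods Appl. Sci.* 22 (2012); arXiv:1002.1772.
9. M. Costabel, M. Dauge, C. Schwab, Exponential convergence of hp-FEM for Maxwell equations with weighted regularization in polygonal domains, *Math. Models Methods Appl. Sci.* 15 (2005).
10. M. Costabel, A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).
11. R. DeVore, K. Scherer, Variable knot, variable degree spline approximation to $x^\beta$, in *Quantitative Approximation*, Academic Press, 1980.
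12. M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, Weighted analytic regularity for the integral fractional Laplacian in polyhedra, arXiv:2307.11679.
13. M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.
14. W. Gui, I. Babuška, The h, p and h-p versions of the finite element method in 1 dimension, *Numer. Math.* 49 (1986).
15. B. Guo, The h-p version of finite element method in $\mathbb R^3$: theory and algorithm, *Proc. ICOSAHOM 1995*.
16. B. Guo, C. Schwab, Analytic regularity of Stokes flow on polygonal domains in countably weighted Sobolev spaces, *J. Comput. Appl. Math.* 190 (2006).
17. Y. He, C. Marcati, C. Schwab, Analytic regularity of solutions to the Navier–Stokes equations with mixed boundary conditions in polygons, *SIAM J. Math. Anal.* 56 (2024).
18. D. Jerison, C. Kenig, Boundary behavior of harmonic functions in non-tangentially accessible domains, *Adv. Math.* 46 (1982).
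19. C. Marcati, C. Schwab, Analytic regularity for the incompressible Navier–Stokes equations in polygons, *SIAM J. Math. Anal.* 52 (2020).
20. J. M. Melenk, D. Wörgötter, Wavenumber-explicit analytic regularity of the heterogeneous Maxwell equations with impedance boundary conditions, arXiv:2603.16334.
21. F. Romor, F. Pichi, G. Stabile, G. Rozza, C. Schwab, ROM for viscous, incompressible flow in polygons: exponential n-width bounds and convergence rate, arXiv:2512.22567.
22. D. Schötzau, C. Schwab, Exponential convergence of hp-FEM for elliptic problems in polyhedra: mixed boundary conditions and anisotropic polynomial degrees, *Found. Comput. Math.* 18 (2018).
23. D. Schötzau, C. Schwab, T. Wihler, hp-dGFEM for second-order mixed elliptic problems in polyhedra, *Math. Comp.* 85 (2016).
24. J. Siciak, On some extremal functions and their applications in the theory of analytic functions of several complex variables, *Trans. Amer. Math. Soc.* 105 (1962).
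25. D. Wilhelmsen, A Markov inequality in several dimensions, *J. Approx. Theory* 11 (1974).
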